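\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\g}{\mathbf g}
\newcommand{\ah}{\overline{\mathbf a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\err}{\mathsf e}
\newcommand{\vv}{\mathsf v}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Complete asymptotics in the local CLT]{Complete asymptotics in the local central limit theorem for gradient field models}
\author{Claude}
\date{Autonomous unpublished manuscript}

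\begin{abstract}
We study the gradient field on $[-N,N]^2\cap\Z^2$ with an even, uniformly convex potential $V$, without assuming that $V''$ is continuous. We prove that $\langle e^{z\phi(0)}\rangle=N^{\g z^2/2}(\Psi(z)+O(N^{-\delta}))$ locally uniformly in $z\in\mathbb C$, with $\Psi$ entire. This gives the local central limit theorem with the optimal rate $1/\log N$, an expansion of the density to all orders, and sharp asymptotics for heights of order $\log N$. The corresponding formula for $\phi(0)-\phi(x)$ answers a question of Spencer on the dipole gas, except that for some positive activities we do not exclude the vanishing of the amplitude.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q_N:=[-N,N]^2\cap\Z^2$, $Q_N^\circ:=Q_{N-1}$ and $\partial Q_N:=Q_N\setminus Q_N^\circ$. Let $\Omega_N$ be the space of functions on $\Z^2$ that vanish outside $Q_N^\circ$. The gradient field with zero boundary condition is the probability measure on $\Omega_N$ given by
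\begin{equation}\label{e.GL}
d\mu_N=Z_N^{-1}\exp\Big[-\sum_{e\in\cE(Q_N)}V(\nabla\phi(e))\Big]\prod_{x\in Q_N^\circ}d\phi(x),
\end{equation}
where $\cE(Q_N)$ is the set of nearest neighbor edges of $Q_N$. We write $\langle\cdot\rangle_{\mu_N}$ for its expectation. Our only assumptions on $V\in C^1(\R)$ are:
\begin{enumerate}
\item[(i)] \emph{Symmetry}: $V$ is even.
\item[(ii)] \emph{Uniform convexity}: $V'$ is Lipschitz and $0<\lambda\le V''\le\Lambda$ almost everywhere.
\end{enumerate}

The model goes back to Brascamp, Lieb and Lebowitz \cite{BLL}. Its infinite volume states were classified by Funaki and Spohn \cite{FS}. Macroscopic averages of the field converge to a Gaussian free field \cite{NS,GOS,Mi}; see \cite{BCS} for a recent extension to nonconvex potentials. Quantitative homogenization was brought to the model in \cite{AW,AD}, and the maximum of the field was studied in \cite{BW,SWZ}.

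Less is known about the height at one point. For $\Lambda<2\lambda$ and $V'''$ bounded, Conlon and Spencer \cite{CS} bounded the third derivative of $t\mapsto\log\langle e^{t(\phi(0)-\phi(x))}\rangle$ uniformly in $x$. The closest result to ours, and the best local limit theorem we know of, is due to Wu \cite{Wu}. Assuming in addition that $V''$ is Lipschitz, it states that the density of $\phi(0)/\sqrt{\log N}$ is within $C(\log N)^{-1/2}$ of a Gaussian density. It rests on asymptotics of $\langle e^{is\phi(0)}\rangle_{\mu_N}$ for $s=o((\log N)^{-1/4})$. An extension to small fixed $s$ is announced there, and larger $s$ is left open.

We remove the regularity assumption and determine the density to all orders. Let $p_N$ be the density of $\phi(0)$, and $g_N$ that of $\phi(0)/\sqrt{\log N}$.

\begin{theorem}\label{t.main}
Assume \textup{(i)} and \textup{(ii)}. There exist $\g>0$ and an even entire function $\Psi$, positive on $\R$ and with $\Psi(0)=1$, such that the following hold for all integers $n\ge0$, all $T<\infty$ and all large $N$.
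\begin{enumerate}
\item[(a)] With $\gamma(x):=(2\pi\g)^{-1/2}e^{-x^2/2\g}$,
\[
\sup_{x\in\R}\Big|g_N(x)-\sum_{k=0}^n\frac{\Psi^{(2k)}(0)}{(2k)!\,(\log N)^k}\,\gamma^{(2k)}(x)\Big|\le\frac{C_n}{(\log N)^{n+1}}.
\]
In particular $\sup|g_N-\gamma|\le C/\log N$.
\item[(b)] With $v:=\g\log N$, uniformly in $|y|\le Tv$,
\[
p_N(y)=\frac{e^{-y^2/2v}}{\sqrt{2\pi v}}\Big(\sum_{k=0}^n\frac{(-1)^k\,\Psi^{(2k)}(y/v)}{2^k\,k!\,v^k}+O(v^{-n-1})\Big).
\]
\item[(c)] The density of $\phi(0)/(\var_{\mu_N}\phi(0))^{1/2}$ is uniformly within $C(\log N)^{-2}$ of the standard Gaussian density.
\end{enumerate}
\end{theorem}

The rate $1/\log N$ in (a) is attained whenever $\Psi''(0)\ne0$. This is already the case for $V(t)=t^2/2$, by \eqref{e.GN0} below. Part (b) shows that $p_N(y)$ is asymptotic to the Gaussian density for all $y=o(\log N)$, and it identifies the correction factor at heights of order $\log N$.

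Theorem \ref{t.main} is deduced from the following result, which holds for every complex $z$. Let $\mathsf r$ be the conformal radius of $(-1,1)^2$ seen from the origin.

\begin{theorem}\label{t.laplace}
Assume \textup{(i)} and \textup{(ii)}. There exist $\g$ and $\Psi$ as in Theorem \ref{t.main}, and $\delta=\delta(\lambda,\Lambda)\in(0,1)$, such that for every $T<\infty$ and $|z|\le T$,
\begin{align}
\big\langle e^{z\phi(0)}\big\rangle_{\mu_N}&=N^{\g z^2/2}\big(\Psi(z)+O(N^{-\delta})\big),\label{e.one}\\
\big\langle e^{z(\phi(0)-\phi(x))}\big\rangle_{\mu_N}&=(|x|/\mathsf r)^{\g z^2}\big(\Psi(z)^2+O(|x|^{-\delta})\big)\qquad(x\neq0,\ N\ge|x|^2).\label{e.two}
\end{align}
The implied constants depend only on $\lambda,\Lambda,T$. If $t\mapsto e^{-V(t)+ct^2/2}$ is positive definite for some $c>0$, then $\Psi(is)>0$ for all $s\in\R$.
\end{theorem}

Being uniform in $N$, \eqref{e.two} also holds for the infinite volume limit $\mu$ of the gradients. Since $\Psi$ is entire, it gives the exact power law for $\langle e^{is(\phi(0)-\phi(x))}\rangle_\mu$ for all real $s$ outside a discrete set. Spencer's question, recorded in \cite{Wu}, asks for such a power law at $s=\pi$ in the lattice dipole gas, for all activities $|\zeta|<1$. This goes beyond the small activities to which renormalization group methods such as \cite{BY} apply.

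\begin{corollary}\label{c.dipole}
Let $V(t)=t^2/2+\zeta\cos t$ with $|\zeta|<1$. Then
\[
\big\langle e^{i\pi(\phi(0)-\phi(x))}\big\rangle_\mu=|x|^{-\pi^2\g}\big(\mathsf A(\zeta)+O(|x|^{-\delta})\big),
\]
where $\mathsf A\ge0$ is continuous on $(-1,1)$. There is $\zeta_0>0$ such that $\mathsf A>0$ on $(-1,\zeta_0)$.
\end{corollary}

This settles the question for $-1<\zeta<\zeta_0$. For the remaining $\zeta$ the formula holds, but we have not proved that $\mathsf A(\zeta)\neq0$.

The difficulty for large $s$ is that $\langle e^{is\phi(0)}\rangle_{\mu_N}$ is far smaller than any homogenization error, so the errors must be kept multiplicative. We write $\phi(0)$ as a sum of contributions of dyadic annuli. These are exactly independent given the gradients along the separating circles, an observation used for upper bounds in \cite[Section 6]{Wu}. We show that the conditional Laplace transform of the $k$-th contribution is a Gaussian one times $1+\err_k$, where $\err_k$ is exponentially small in $k$, even in $L^q$ with $q$ of order $k^2$. H\"older's inequality then controls the whole product. Related decompositions with thin boundary layers appear in \cite{BW,Wu,SWZ}. We use neither Miller's coupling \cite{Mi} nor the homogenization results of \cite{AW,Wu}.

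The homogenization input is a linear relation between the mean flux and the mean gradient, which we prove directly. The proof combines the dynamical coupling of \cite{FS}, the use of periodic Langevin dynamics as correctors from \cite{AD}, and Tartar's oscillating test functions \cite{MT}. That the noise can compensate for a rough $V''$ was observed by Armstrong and Dario \cite{AD}, with a modulus that depends on $V''$. We obtain an algebraic rate from It\^o's formula, in the manner of the It\^o--Tanaka trick \cite{FGP}.

Section \ref{s.char} derives Theorem \ref{t.main} from Theorem \ref{t.laplace} and a bound at high frequency. Section \ref{s.prelim} collects the tools we quote. The linear response estimate is proved in Section \ref{s.response}, Theorem \ref{t.laplace} and Corollary \ref{c.dipole} in Section \ref{s.decouple}, and the high frequency bound in Section \ref{s.MW}.

\section{Estimates for characteristic functions}\label{s.char}

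Besides Theorem \ref{t.laplace} we need the following bound.

\begin{lemma}\label{l.MW}
There is $C_*<\infty$ such that for large $N$, all $t\in\R$ and all real $|s|\ge C_*$,
\[
\big|\big\langle e^{(t+is)\phi(0)}\big\rangle_{\mu_N}\big|\le(C_*/|s|)^{\log N}\big\langle e^{t\phi(0)}\big\rangle_{\mu_N}.
\]
\end{lemma}

In the terminology of \cite{FMN}, \eqref{e.one} is mod-Gaussian convergence, and the next argument is the usual way to exploit it.

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $|t|\le T$ and $S:=eC_*$. Apply Fourier inversion to $e^{ty}p_N(y)$, using \eqref{e.one} for $|s|\le S$ and Lemma \ref{l.MW} for $|s|>S$. Since $\int_{|s|>S}(C_*/|s|)^{\log N}ds\le C/N$, we get, uniformly in $y\in\R$,
\begin{equation}\label{e.inv}
p_N(y)=e^{vt^2/2-ty}\Big(\frac1{2\pi}\int_{-S}^S\Psi(t+is)\,e^{-vs^2/2+is(vt-y)}\,ds+O(N^{-\delta})\Big).
\end{equation}
Replace $\Psi(t+is)$ by its Taylor polynomial of degree $2n+1$ in $s$. This changes the integral by $O(v^{-n-3/2})$. Extending the integral to $\R$ then costs $O(N^{-c})$. The choice $t=0$ gives (a), since $\Psi$ is even. The choice $t=y/v$ gives (b), since odd powers of $s$ then integrate to zero.

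For (c), Cauchy's estimate and \eqref{e.one} give $\sigma^2:=\var_{\mu_N}\phi(0)=v+\Psi''(0)+O(N^{-\delta})$. Hence
\[
\Psi(is)e^{-vs^2/2}=e^{-\sigma^2s^2/2}\big(1+O(s^4+N^{-\delta})\big)\qquad(|s|\le S).
\]
By \eqref{e.inv} with $t=0$, $p_N$ is within $C\sigma^{-5}$ of the centered Gaussian density of variance $\sigma^2$. Rescaling by $\sigma$ proves (c).
\end{proof}

\section{Preliminaries and notation}\label{s.prelim}

Edges are oriented as $e=(x,x+e_i)$, and $\nabla\phi(e)=\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. For functions on edges we write $(h,h')=\sum_eh(e)h'(e)$, and $|h|_2$, $|h|_\infty$ for the $\ell^2$ and $\ell^\infty$ norms. The adjoint of $\nabla$ is $\nabla^*$. The average of $\psi$ over the endpoints of $e$ is $\bar\psi(e)$, so that
\[
\nabla(\psi\psi')=\bar\psi\,\nabla\psi'+\bar\psi'\,\nabla\psi .
\]
The $L^q$ norm of a random variable is $\|\cdot\|_q$. We fix a Borel version of $V''$ with values in $[\lambda,\Lambda]$.

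The exponents $\alpha,\beta,\kappa,\delta$ depend only on $\lambda,\Lambda$, and $\delta$ may decrease from line to line. The constants $C,c$ may also depend on the parameters $q,T,A$ of the statement at hand. The scales $R$ and $d$ are always taken large.

For $f:\partial Q_R\to\R$ and $j:\cE(Q_R)\to\R$, let $\mu_R^{f,j}$ be the law of the field on $Q_R$ with boundary values $f$ and density proportional to $\exp[-\sum_eV(\nabla\phi(e))+(j,\nabla\phi)]$. Its expectation is $\E_R^{f,j}$.

\subsection*{The Brascamp--Lieb inequality}
For every measure in this paper, including the conditional ones, the vector of gradients has a density proportional to $\exp[-\sum_eV(\gamma_e)+(j,\gamma)]$ on an affine subspace of a finite dimensional space. The Brascamp--Lieb inequality \cite{BL} gives
\begin{equation}\label{e.BL}
\var F(\nabla\phi)\le\lambda^{-1}\,\E\sum_e(\partial_eF)^2 .
\end{equation}
Since \eqref{e.BL} holds for every $j$, we have
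\begin{equation}\label{e.BLexp}
\log\E e^{(h,\nabla\phi)}\le\E(h,\nabla\phi)+\frac{|h|_2^2}{2\lambda},
\end{equation}
and
\begin{equation}\label{e.shift}
\text{adding $h'$ to $j$ changes $\E(h,\nabla\phi)$ by at most $|h|_2|h'|_2/\lambda$.}
\end{equation}
On $\Z^2$, on a box or on a torus, the standard bound on the effective resistance lets us write $\phi(x)-\phi(y)=(h,\nabla\phi)$ with $|h|_2^2\le C\log(2+|x-y|)$. So \eqref{e.BLexp} and a union bound give, for any set $D$ of diameter at most $CR$,
\begin{equation}\label{e.max}
\big\|\osc_D(\phi-\E\phi)\big\|_q\le C\log R .
\end{equation}
The measure $\mu_N$ is centered, by (i).

\subsection*{Langevin dynamics}
Let $\mathcal H$ be a strongly convex function with Lipschitz gradient on a finite dimensional space, and let $B$ be a two-sided Brownian motion. The equation $d\phi=-D\mathcal H(\phi)\,dt+\sqrt2\,dB$ is a contraction. It therefore has a unique stationary solution, the limit of solutions started at times tending to $-\infty$. This solution is a shift-covariant function of the past increments of $B$. It is reversible, with marginal proportional to $e^{-\mathcal H}$.

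Drive the dynamics of $\mu_R^{f,0}$ and $\mu_R^{0,0}$ by the same $B$, as in \cite{FS}. Their difference $w$ solves $\dot w=-\nabla^*(a\nabla w)$ in $Q_R^\circ$ for some $\lambda\le a\le\Lambda$. By the maximum principle,
\begin{equation}\label{e.maxpr}
|w|\le\max|f|,\qquad\text{and hence}\qquad|\E_R^{f,0}\phi(x)|\le\max|f|.
\end{equation}

We use the Nash continuity estimate \cite[Proposition B.6]{GOS}; see also \cite[Proposition 2.1]{FSe}.

\begin{proposition}\label{p.nash}
There are $\alpha\in(0,\frac12]$ and $C<\infty$, depending only on $\lambda,\Lambda$, such that if $\lambda\le a_t(e)\le\Lambda$ and $w$ is a bounded solution of $\dot w=-\nabla^*(a\nabla w)$ on $[0,s]\times\Z^2$, then $|\nabla w_s|_\infty\le Cs^{-2\alpha}|w_0|_\infty$.
\end{proposition}

The estimate is usually stated for $a$ continuous in time. Our coefficients are measurable in time and constant outside a finite set of edges, and this case follows by approximation in $L^1$.

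\subsection*{The potential kernel}
Let $G$ be the potential kernel, normalized by $\nabla^*\nabla G=\delta_0$ and $G(0)=0$. By \cite[Theorem 4.4.4]{LL}, there is a constant $c_*>0$ such that
\begin{equation}\label{e.G}
G(x)=-\tfrac1{2\pi}\log|x|-c_*+O(|x|^{-2}).
\end{equation}
Let $G_N\in\Omega_N$ solve $\nabla^*\nabla G_N=\delta_0$ in $Q_N^\circ$. Then $\phi(0)=(\nabla G,\nabla\phi)=(\nabla G_N,\nabla\phi)$ for $\phi\in\Omega_N$.

Let $H$ be the harmonic function in $(-1,1)^2$ with boundary values $\frac1{2\pi}\log|y|$. Odd reflection of $H-\frac1{2\pi}\log|y|$ shows that $H$ is smooth on the closed square. Thus the discrete Laplacian of $H(\cdot/N)$ is $O(N^{-4})$, and the maximum principle gives
\begin{equation}\label{e.GN}
G_N(x)-G(x)=\tfrac1{2\pi}\log N+c_*+H(x/N)+O(N^{-2})\qquad(x\in Q_N).
\end{equation}
Since $H(0)=\frac1{2\pi}\log\mathsf r>0$,
\begin{equation}\label{e.GN0}
G_N(0)=\tfrac1{2\pi}\log(\mathsf rN)+c_*+O(N^{-2}).
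\end{equation}

Finally, the next lemma transfers estimates from real to complex arguments.

\begin{lemma}\label{l.interp}
Let $F$ be entire, with $|F|\le\eps$ on $[-1,1]$ and $|F|\le M$ for $|z|\le(2T+1)^2$. Then $|F|\le\sqrt{\eps M}$ for $|z|\le T$.
\end{lemma}

\begin{proof}
We may assume $\eps\le M$. Apply the three circles theorem to $F(\frac12(\omega+\omega^{-1}))$ on $1\le|\omega|\le(2T+1)^2$. Every $|z|\le T$ has a preimage with $1\le|\omega|\le2T+1$.
\end{proof}

\section{Quantitative linear response}\label{s.response}

The goal of this section is to show that the mean flux is proportional to the mean gradient, with an error much smaller than the natural size $1/R$ of either. Set
\[
[\eta]_R:=|\eta|_\infty+R|\nabla\eta|_\infty+R^2|\nabla^2\eta|_\infty .
\]

\begin{proposition}\label{p.response}
There exist $\ah=\ah(V)\in[\lambda,\Lambda]$ and $\kappa\in(0,1)$ such that for all $f,j$, all $\eta$ supported in $Q_{R/2}$ and $i\in\{1,2\}$,
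\[
\Big|\sum_x\eta(x)\,\E_R^{f,j}\big[V'(\nabla_i\phi(x))-\ah\,\nabla_i\phi(x)\big]\Big|\le C[\eta]_R\,K^3R^{1-\kappa},
\]
where $K:=1+\osc f+R|j|_\infty$.
\end{proposition}

\subsection{Estimates on differences of dynamics}
Let $E:=\cE(Q_{3R/4})$.

\begin{lemma}\label{l.diff}
Let $(w_t,a_t)$ be a stationary process with $\lambda\le a\le\Lambda$ and $\dot w=-\nabla^*(a\nabla w-j)$ in $Q_R^\circ$, where $j$ is deterministic. Suppose that $R|j|_\infty+\|\max_{Q_R}|w|\|_q\le L$ for some $q\in[2,\infty]$. Then
\[
\E\sum_{e\in E}|\nabla w(e)|^2\le CL^2,\qquad\big\|\max_E|\nabla w|\big\|_q\le CLR^{-\alpha}.
\]
\end{lemma}

\begin{proof}
Let $0\le\vartheta\le1$ be supported in $Q_R^\circ$, equal to $1$ on $Q_{3R/4}$, with $|\nabla\vartheta|\le C/R$. Stationarity gives $\E(\nabla(\vartheta^2w),a\nabla w-j)=0$. We have $\nabla(\vartheta^2w)=\overline{\vartheta^2}\,\nabla w+2\bar w\bar\vartheta\nabla\vartheta$ and $\bar\vartheta^2\le\overline{\vartheta^2}$. Young's inequality then gives
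\[
\E\sum_e\overline{\vartheta^2}|\nabla w|^2\le C\,\E|\bar w\nabla\vartheta|_2^2+C|j|_2^2\le CL^2.
\]

For the second bound, extend $a$ by $\lambda$ outside $Q_R$. The function $w\one_{Q_R^\circ}$ solves the equation of Proposition \ref{p.nash} on $\Z^2$ with two source terms. The first is bounded by $4|j|_\infty$. The second is bounded by $C\max|w_t|$ and is supported within distance $1$ of $\partial Q_R$.

Apply Duhamel's formula on $[0,s]$ with $s=\sqrt R$. A walk with jump rate at most $4\Lambda$ makes $R/4-1$ jumps by time $s$ with probability at most $Ce^{-R/8}$. Therefore
\[
\max_E|\nabla w_s|\le CR^{-\alpha}\max|w_0|+8s|j|_\infty+Ce^{-R/8}\int_0^s\max|w_t|\,dt .
\]
Take $L^q$ norms and use stationarity.
\end{proof}

\subsection{Proof of Proposition \ref{p.response}}
By symmetry we take $i=1$. We also assume $[\eta]_R=1$ and, after subtracting a constant, $|f|\le K$. Put $L:=K\log R$.

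\smallskip
\textbf{Step 1. Three coupled dynamics.}
Embed $Q_R$ in the torus $\mathbb T=(\Z/4R\Z)^2$. Let $\iota$ be the indicator of the horizontal edges. Let $\pi_p$ be the measure on fields on $\mathbb T$ vanishing at $(2R,2R)$, with density proportional to $\exp[-\sum_eV(\nabla\phi+p\iota)]$. Under $\pi_p$ the law of $\nabla\phi$ is translation invariant, so $\E\phi=0$. By the reflection $x_2\mapsto-x_2$, the mean of $V'(\nabla\phi+p\iota)$ equals $\tau(p)\iota$ for some number $\tau(p)$, and $\tau(0)=0$. We fix
\[
p:=R^{\alpha/2-1},\qquad a_R:=\tau(p)/p .
\]

Let $\phi$ and $\phi'$ be the stationary dynamics of $\pi_0$ and $\mu_R^{f,j}$, driven by the same Brownian motions. By reversibility, $t\mapsto\phi_{-t}$ is the stationary dynamics of $\pi_0$ for another Brownian motion, which is read off from the path. Let $t\mapsto\phi^p_{-t}$ be the stationary dynamics of $\pi_p$ driven by that Brownian motion. The triple $(\phi,\phi',\phi^p)$ is jointly stationary. Define
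\[
w:=\phi'-\phi,\qquad\chi:=\phi^p-\phi,\qquad v:=px_1+\chi\ \text{ on }Q_R.
\]
We write $\nabla v=p\iota+\nabla\chi$ on all of $\mathbb T$, and set
\[
a:=\int_0^1V''(\nabla\phi+\theta\nabla w)\,d\theta,\qquad b:=\int_0^1V''(\nabla\phi+\theta\nabla v)\,d\theta .
\]
Then
\begin{equation}\label{e.eqs}
\dot w=-\nabla^*(a\nabla w-j)\ \text{ in }Q_R^\circ,\qquad\dot\chi=\nabla^*(b\nabla v)\ \text{ in }\mathbb T\setminus\{(2R,2R)\}.
\end{equation}
Moreover $\E\chi=0$, $\E\chi(x)^2\le C\log R$ and $\E[b\nabla v]=pa_R\iota$.

Stationarity of $\sum\chi^2$ gives $\E(\nabla\chi,b\nabla v)=0$, that is, $\E(\nabla v,b\nabla v)=a_Rp^2|\mathbb T|$. We also have $(\iota,\nabla v)=p|\mathbb T|$ and $\E(\iota,b\nabla v)=a_Rp|\mathbb T|$. Cauchy--Schwarz now yields
\begin{equation}\label{e.venergy}
\lambda\le a_R\le\Lambda,\qquad\E|\nabla v|_2^2\le Cp^2R^2 .
\end{equation}

By \eqref{e.maxpr} and \eqref{e.shift}, $|\E\phi'|\le CK\sqrt{\log R}$. So \eqref{e.max} gives, for every $q<\infty$,
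\[
\big\|\max_{Q_R}|w|\big\|_q\le CL,\qquad\big\|\max_{Q_R}|v|\big\|_q\le CR^{\alpha/2}.
\]
Lemma \ref{l.diff}, applied to $w$ and to the time reversal of $v$, gives
\begin{equation}\label{e.apriori}
\E\sum_E|\nabla w|^2\le CL^2,\qquad\big\|\max_E|\nabla w|\big\|_q\le CLR^{-\alpha},\qquad\big\|\max_E|\nabla v|\big\|_q\le CR^{-\alpha/2}.
\end{equation}

Let $\xi:=\E_R^{f,j}[V'(\nabla\phi)-a_R\nabla\phi]=\E[(a-a_R)\nabla w]$. Then $\sum_E\xi^2\le CL^2$. In Steps 2 and 3 we prove
\begin{equation}\label{e.goal}
|(\bar\eta\iota,\xi)|\le CK^3R^{1-\alpha/5}.
\end{equation}
The left side is at most $CRL$, which suffices if $K>R^{\alpha/5}$. So we assume $K\le R^{\alpha/5}$.

\smallskip
\textbf{Step 2. A duality identity.}
Stationarity of $\sum\eta w\chi$, together with \eqref{e.eqs} and $\E\chi=0$, gives
\[
\E(\nabla(\eta\chi),a\nabla w)=\E(\nabla(\eta w),b\nabla v).
\]
Expand both gradients, substitute $\nabla\chi=\nabla v-p\iota$, and use $(\bar w\nabla\eta,\iota)=-(\bar\eta\nabla w,\iota)$. The result is
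\begin{equation}\label{e.dual}
p\,(\bar\eta\iota,\xi)=\E(\bar\eta(a-b)\nabla w,\nabla v)+\E(\bar\chi\nabla\eta,a\nabla w)-\E(\bar w\nabla\eta,I),
\end{equation}
where $I:=b\nabla v-\E[b\nabla v]$. By Cauchy--Schwarz and \eqref{e.apriori}, the second term on the right is $O(L\sqrt{\log R})$.

For the third term, regard the components $F_i$ of $\bar w\nabla\eta$ and $I_i$ of $I$, for $i=1,2$, as functions on $\mathbb T$. Expand them in a real orthonormal eigenbasis of $\nabla^*\nabla$, with eigenvalues $\nu_k$. Since $b\nabla v=V'(\nabla\phi^p+p\iota)-V'(\nabla\phi)$, applying \eqref{e.BL} to $\pi_p$ and to $\pi_0$ gives $\E\hat I_i(k)^2\le C$. Hence
\[
\E\sum_k\frac{\hat I_i(k)^2}{\nu_k+R^{-2}}\le CR^2\log R .
\]
On the other hand, by \eqref{e.apriori},
\[
\E\sum_k(\nu_k+R^{-2})\hat F_i(k)^2=\E\big[|\nabla F_i|_2^2+R^{-2}|F_i|_2^2\big]\le CL^2R^{-2}.
\]
So the third term is also $O(L\sqrt{\log R})$.

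\smallskip
\textbf{Step 3. Time averages of $a-b$ are small.}
Fix an edge $e$ with $\bar\eta(e)\ne0$, and put $X_t=\nabla\phi_t(e)$ and $y_t=\nabla w_t(e)$. The semimartingale $X$ has quadratic variation $4t$, and both $X$ and its drift have bounded moments of every order. The process $y$ is adapted and $C^1$. By \eqref{e.eqs} and \eqref{e.apriori}, $\|y\|_q+\|\dot y\|_q\le CR^{-\alpha/2}$.

It\^o's formula holds for $V$, by the It\^o--Tanaka and occupation time formulas \cite[Chapter VI]{RY}. For $\theta\in[0,1]$ it gives
\begin{multline*}
2\int_0^t\big[V''(X+\theta y)-V''(X)\big]ds=\big[V(X+\theta y)-V(X)\big]_0^t\\
-\int_0^t\big[V'(X+\theta y)-V'(X)\big]dX-\theta\int_0^tV'(X+\theta y)\,\dot y\,ds .
\end{multline*}
As $V'$ is Lipschitz, the Burkholder--Davis--Gundy and H\"older inequalities bound the right side in $L^q$ by $CR^{-\alpha/2}$ for $t\le1$. Integrating over $\theta$, we get the same bound for $\int_0^t(a_s(e)-V''(X_s))\,ds$. The same argument in reversed time, with $\nabla v$ in place of $\nabla w$, applies to $b$. Therefore
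\[
\Delta_t:=\int_0^t(a_s-b_s)(e)\,ds\qquad\text{satisfies}\qquad\|\Delta_t\|_q\le CR^{-\alpha/2}\quad(0\le t\le1).
\]
Taking $q=40/\alpha$ gives $\P(|\Delta_t|>R^{-\alpha/4})\le CR^{-10}$. Also $|\Delta_t|\le\Lambda$ always.

Let $\omega_e=\nabla w(e)\nabla v(e)$. It is $C^1$ in time, and $\|\omega_e\|_2+\|\dot\omega_e\|_2\le C$ by \eqref{e.eqs} and \eqref{e.apriori}. Stationarity and integration by parts in time give
\[
\big|\E[(a-b)(e)\,\omega_e]\big|=\Big|\E\Big[\Delta_1\omega_e(1)-\int_0^1\Delta_t\,\dot\omega_e(t)\,dt\Big]\Big|\le R^{-\alpha/4}\,\E\big[|\omega_e|+|\dot\omega_e|\big]+CR^{-5}.
\]
By \eqref{e.eqs}, \eqref{e.venergy}, \eqref{e.apriori} and Cauchy--Schwarz, the sum of $\E[|\omega_e|+|\dot\omega_e|]$ over these edges is at most $CLpR$. Returning to \eqref{e.dual}, we find
\[
|(\bar\eta\iota,\xi)|\le CLR^{1-\alpha/4}+CL\sqrt{\log R}\;R^{1-\alpha/2}.
\]
This proves \eqref{e.goal}. Replacing $\bar\eta(x,x+e_1)$ by $\eta(x)$ in \eqref{e.goal} costs at most $C|\nabla\eta|_2L\le CL$. So the proposition holds with $a_R$ in place of $\ah$ and $\alpha/5$ in place of $\kappa$.

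\smallskip
\textbf{Step 4. Convergence of $a_R$.}
Let $R\le R'\le2R$. Sample $\phi$ from $\pi_{1/R}$ on the torus of side $8R$, and put $\psi=\phi+x_1/R$. Given its boundary values $f$, the law of $\psi$ on $Q_R$ is $\mu_R^{f,0}$, and likewise on $Q_{R'}$. In both cases $\E K^3\le C\log^3R$ by \eqref{e.max}.

Take $\eta=\eta_0(\cdot/R)$, with a fixed smooth nonzero $\eta_0\ge0$ supported in $(-\frac12,\frac12)^2$. Average the estimate of Step 3 over $f$, once for $R$ and once for $R'$, and subtract. Since $\E\nabla_1\psi=1/R$ and $\sum\eta\ge cR^2$, we get
\[
|a_R-a_{R'}|\le CR^{-\alpha/5}\log^3R .
\]
So $a_R$ converges, at the same rate, to some $\ah\in[\lambda,\Lambda]$. Finally, $|\sum_x\eta(x)\E_R^{f,j}\nabla_1\phi(x)|\le CRL$ by \eqref{e.apriori}. We may thus replace $a_R$ by $\ah$, and the proposition holds with $\kappa=\alpha/6$. \qed

\section{Decoupling of the field}\label{s.decouple}

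In this section $\phi$ is sampled from $\mu_N$, and $\g:=1/(2\pi\ah)$.

\subsection{Conditional Gaussian approximation}
For a subspace $\cT\subseteq\Omega_N$, let $\E_\cT$ be the conditional expectation given $\phi$ modulo $\cT$. It averages over $\phi+\cT$ with the density in \eqref{e.GL}. For a scale $d$ we put
\[
\beta:=\kappa/9,\qquad\eps:=d^{-\beta},\qquad\ell:=\eps d .
\]
We call a real edge function $h$ \emph{$(A,d)$-regular for $\cT$} if $|h|_2\le A$, $|h|_\infty\le A/d$, and there is $u\in\cT$ such that:
\begin{enumerate}
\item[(R1)] $|h-\nabla u|_2^2\le A\eps$, and $|\nabla^mu|_\infty\le A\ell^{-m}$ for $m=1,2,3$;
\item[(R2)] $u$ is supported in a box of side $Ad/\eps$;
\item[(R3)] $\cT$ contains every function supported within distance $\ell$ of the support of $\nabla u$.
\end{enumerate}

\begin{proposition}\label{p.gauss}
Let $h$ be $(A,d)$-regular for $\cT$, and define $\err(z)$ by
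\[
\E_\cT\,e^{z(h,\nabla\phi)}=e^{z^2|h|_2^2/2\ah}\,\big(1+\err(z)\big).
\]
There are $C,c$ depending only on $\lambda,\Lambda,A,T$ such that, for $|z|\le T$ and all $q\ge1$,
\[
\|\err(z)\|_q\le C\eps^{1/8}+C\exp\big(Cq-c\,\eps^{-1/2}/q\big).
\]
\end{proposition}

\begin{proof}
Let $D$ be the $\ell$-neighborhood of the box in (R2). Let $\mathcal A$ be the event that
\[
\osc_D\E_\cT\phi\le\eps^{-1}\qquad\text{and}\qquad|\E_\cT(h-\nabla u,\nabla\phi)|\le\eps^{1/4}.
\]
By Jensen's inequality, \eqref{e.BLexp} and a union bound, $\P(\mathcal A^c)\le C\exp(-c\eps^{-1/2})$. The first two of these also give $\|\err(z)\|_{2q}\le Ce^{Cq}$. So Cauchy--Schwarz bounds $\|\err(z)\one_{\mathcal A^c}\|_q$ by the second term in the statement. It remains to show that $|\err(z)|\le C\eps^{1/8}$ on $\mathcal A$.

Fix a configuration in $\mathcal A$ and a real $|t|\le1$. Let $\E^t$ be the conditional measure tilted by $e^{t(h,\nabla\phi)}$. Integration by parts in the direction $u\in\cT$ gives
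\begin{equation}\label{e.ibp}
\E^t(\nabla u,V'(\nabla\phi))=t\,(h,\nabla u)=t|h|_2^2+O(\eps^{1/2}).
\end{equation}

Let $R=\lfloor\ell/4\rfloor$. Take a partition of unity $(\vartheta_m)$ on $\Z^2$, with $\vartheta_m$ supported in a box $x_m+Q_{R/2}$ and $[\vartheta_m]_R\le C$, such that at most $C\eps^{-4}$ of the functions $\eta=\vartheta_m\nabla_iu$ are nonzero. By (R1), each has $[\eta]_R\le C/\ell$.

For each such $m$, (R3) shows that under $\E^t$ the conditional law of the field in $x_m+Q_R$, given its boundary values $f$, is a translate of $\mu_R^{f,th}$. The definition of $\mathcal A$, together with \eqref{e.shift} and \eqref{e.max}, gives $\E^tK^3\le C\eps^{-3}$. Summing Proposition \ref{p.response} over the partition, we obtain
\[
\big|\E^t(\nabla u,V'(\nabla\phi)-\ah\nabla\phi)\big|\le C\eps^{-4}\,\ell^{-1}\,\eps^{-3}\,\ell^{1-\kappa}\le C\eps,
\]
because $\ell^{-\kappa}=d^{-9\beta(1-\beta)}\le\eps^8$. Also $|\E^t(h-\nabla u,\nabla\phi)|\le C\eps^{1/4}$, by the definition of $\mathcal A$ and \eqref{e.shift}. Combining these bounds with \eqref{e.ibp},
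\[
\frac d{dt}\log\E_\cT e^{t(h,\nabla\phi)}=\E^t(h,\nabla\phi)=\frac{t|h|_2^2}{\ah}+O(\eps^{1/4}).
\]
Hence $|\err|\le C\eps^{1/4}$ on $[-1,1]$. The case $t=0$ also shows that $|\E_\cT(h,\nabla\phi)|\le C$. By \eqref{e.BLexp}, the entire function $\err$ is therefore bounded on each disc by a deterministic constant. Lemma \ref{l.interp} finishes the proof.
\end{proof}

\subsection{Dyadic layers}
For $k\ge0$ let $D_k:=\{x\in\Z^2:|x|<2^k\}$, and let $\Gamma_k$ be its outer vertex boundary. Let $\cE_k$ be the set of edges with an endpoint in $D_k$, and $\cE_{-1}:=\emptyset$. Define
\[
h_k:=\one_{\cE_k\setminus\cE_{k-1}}\nabla G,\qquad S_n:=\sum_{k=0}^n(h_k,\nabla\phi),\qquad\vv_n:=\ah^{-1}\sum_{k=0}^n|h_k|_2^2 .
\]
By \eqref{e.G}, $|h_k|_2\le C$, and $|h_k|_2\ge c$ for large $k$. Summation by parts shows that $\phi(0)-S_n$ depends only on the values of $\phi$ on $\Gamma_n$.

Let $\cT_k$ be the space of functions that vanish outside $D_k$ and, if $k\ge1$, are constant on $D_{k-1}\cup\Gamma_{k-1}$. The gradient of such a function is supported in $\cE_k\setminus\cE_{k-1}$. We always assume that the discs in use lie in $Q_N^\circ$.

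\begin{lemma}\label{l.regular}
There is an absolute constant $A$ such that the following hold for large $d$. In \textup{(b)} and \textup{(c)}, $n$ is defined by $d/8<2^n\le d/4$.
\begin{enumerate}
\item[(a)] If $d=2^k$, then $h_k$ is $(A,d)$-regular for $\cT_k$.
\item[(b)] If $d=N$, then $h:=\nabla G_N-\one_{\cE_n}\nabla G$ is $(A,d)$-regular for $\Omega_N$, and
\[
|h|_2^2+\ah\vv_n=G_N(0)+O(1/d).
\]
\item[(c)] If $d=|x|$ and $N\ge d^2$, then $h:=\one_{\cE_n^c}\nabla G-(\one_{\cE_n^c}\nabla G)(\cdot-x)$ is $(A,d)$-regular for $\Omega_N$, and
\[
|h|_2^2+2\ah\vv_n=-2G(x)+O(1/d).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=2^n/d$. In the three cases, define a Lipschitz function $U$ on $\R^2$ by
\begin{align*}
\text{(a)}\quad U(y)&=-\tfrac1{2\pi}\log\min(\max(|y|,\tfrac12),1),\\
\text{(b)}\quad U(y)&=\big(H(y)-\tfrac1{2\pi}\log\max(|y|,r)\big)\one_{[-1,1]^2}(y),\\
\text{(c)}\quad U(y)&=\tfrac1{2\pi}\log\max(|y-x/d|,r)-\tfrac1{2\pi}\log\max(|y|,r).
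\end{align*}
By \eqref{e.G} and \eqref{e.GN}, the difference $h-\nabla[U(\cdot/d)]$ is $O(1/d)$ on the $O(d)$ edges next to the curves where $U$ is not smooth. At any other edge, located at $y\in\Z^2$, it is $O((d+|y|)^{-2})$. Its squared $\ell^2$ norm is thus $O(1/d)$, and the bounds on $|h|_2$ and $|h|_\infty$ follow.

We take $u=U_\eps(\cdot/d)$, where $U_\eps$ is defined as follows.
\begin{itemize}
\item In (a), $U_\eps(y)=\frac1{2\pi}\int_{|y|}^\infty\vartheta(s)\,ds/s$. Here $\vartheta$ is a smooth cutoff supported in $[\frac12+2\eps,1-2\eps]$ and equal to $1$ on $[\frac12+3\eps,1-3\eps]$.
\item In (b) and (c), first smooth the function $s\mapsto\max(s,r)$ on $[r-\eps,r+\eps]$, and then multiply by a smooth cutoff. In (b) the cutoff vanishes within $2\eps$ of the boundary of the square and equals $1$ beyond distance $3\eps$. In (c) it equals $1$ for $|y|\le1/\eps$ and vanishes for $|y|\ge2/\eps$.
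\end{itemize}
In (b), $U$ is Lipschitz and vanishes on the boundary of the square. So in every case the $m$-th derivatives of $U_\eps$ are $O(\eps^{1-m})$ for $m=1,2,3$. The gradients of $U_\eps$ and $U$ agree outside strips of width $O(\eps)$ and bounded length, except in the region $|y|\ge1/\eps$ in case (c), where both are $O(|y|^{-2})$. This gives (R1). Properties (R2) and (R3) hold by construction.

It remains to compute the energies. Suppose $\psi$ is discrete harmonic in $D_n$. On $\Gamma_n$, which has $O(2^n)$ points, $G$ is within $C2^{-n}$ of a constant. Subtracting this constant and summing by parts gives
\[
|(\one_{\cE_n}\nabla G,\nabla\psi)|\le C\max_{\cE_n}|\nabla\psi| .
\]
In (b), take $\psi=G_N-G$. This shows that $h$ and $\one_{\cE_n}\nabla G$ are orthogonal up to $O(1/d)$. Their sum is $\nabla G_N$, whose squared norm is $G_N(0)$.

In (c), take $\psi=G(\cdot-x)$, and argue symmetrically around $x$. The fields $h$, $\one_{\cE_n}\nabla G$ and $-(\one_{\cE_n}\nabla G)(\cdot-x)$ are then pairwise orthogonal up to $O(1/d)$. Their sum is $\nabla(G-G(\cdot-x))$, whose squared norm is $-2G(x)$.
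\end{proof}

\subsection{The product formula}
Define
\[
M_k(z):=\E_{\cT_k}e^{z(h_k,\nabla\phi)}=e^{z^2|h_k|_2^2/2\ah}(1+\err_k(z)),\qquad P_n(z):=\prod_{k=0}^n(1+\err_k(z)).
\]
The variable $M_k(z)$ is a function of the gradients in $\cE_k\setminus\cE_{k-1}$ only. It is therefore unchanged when an element of $\cT_{k'}$, $k'\ne k$, is added to $\phi$. Let $-1\le m<n$, and let $F$ be unchanged by all $\cT_k$ with $m<k\le n$. Applying the conditional expectations $\E_{\cT_k}$ one after another gives the exact identity
\begin{equation}\label{e.product}
\big\langle Fe^{z(S_n-S_m)}\big\rangle_{\mu_N}=\Big\langle F\prod_{k=m+1}^nM_k(z)\Big\rangle_{\mu_N}.
\end{equation}

Fix $q\ge1$ and put $q_k=2q(k+1)^2$, so that $\sum_k1/q_k<1/q$. Proposition \ref{p.gauss} and Lemma \ref{l.regular}(a) give $\|\err_k(z)\|_{q_k}\le C2^{-\beta k/8}$ for $|z|\le T$. For the finitely many small $k$ this follows from \eqref{e.BLexp}. Expanding the products and using H\"older's inequality, we obtain for $|z|\le T$ and $0\le m<n$
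\begin{equation}\label{e.holder}
\|P_n\|_q\le C,\qquad\Big\|\prod_{k=m+1}^n(1+\err_k)-1\Big\|_q+\|P_n-P_m\|_q\le C2^{-\beta m/8}.
\end{equation}

Let $\cF_n$ be generated by the field outside $D_n$. By \eqref{e.product},
\[
W_n(z):=e^{-z^2\vv_n/2}\,\E[e^{zS_n}\mid\cF_n]=\E[P_n(z)\mid\cF_n].
\]

\begin{proposition}\label{p.core}
There is an even entire function $\Psi_*$ such that for $|z|\le T$,
\[
\|W_n(z)-\Psi_*(z)\|_4\le C2^{-\delta n},
\]
uniformly in $N$. The same bound holds if the construction is centered at any $x$ with $x+D_n\subseteq Q_N^\circ$.
\end{proposition}

\begin{proof}
None of the estimates depends on the center, so we work at the origin. First let $t\in[-1,1]$. Put $R=2^{n-1}$, so that $Q_R\subseteq D_n$. For $m\le n/4$ let $\Xi(f):=\E_R^{f,0}e^{tS_m}$. This is unchanged if a constant is added to $f$.

By \eqref{e.maxpr} and Lemma \ref{l.diff} with $q=\infty$, the measures $\mu_R^{f,0}$ and $\mu_R^{0,0}$ can be coupled so that their gradients on $\cE_m$ differ by at most $CR^{-\alpha}\osc f$. Since $\sum_{\cE_m}|\nabla G|\le C2^m$,
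\[
|\Xi(f)-\Xi(0)|\le C2^mR^{-\alpha}(\osc f)\big(\Xi(f)+\Xi(0)\big).
\]
Now take $f=\phi|_{\partial Q_R}$. Jensen's inequality and \eqref{e.BLexp} give $\|\Xi(f)\|_8+\Xi(0)\le C2^{Cm}$. With \eqref{e.max}, we get for some $C_1\ge1$
\[
\|\Xi(f)-\Xi(0)\|_4\le Cn\,2^{C_1m-\alpha n}.
\]
By \eqref{e.product}, $\E[P_m(t)\mid\cF_n]=e^{-t^2\vv_m/2}\,\E[\Xi(f)\mid\cF_n]$. Choose $m=\lfloor\alpha n/2C_1\rfloor$ and put $c_n(t):=e^{-t^2\vv_m/2}\,\Xi(0)$. This number depends neither on $N$ nor on the center. Using \eqref{e.holder}, we find
\[
\|W_n(t)-c_n(t)\|_4\le C2^{-\delta n}.
\]

Take expectations with $N=2^{n+2}$ and use \eqref{e.holder} again. This gives $|c_{n+1}(t)-c_n(t)|\le C2^{-\delta n}$, so $c_n$ converges on $[-1,1]$ at a geometric rate. The even entire functions $\langle P_n(z)\rangle_{\mu_{2^{n+2}}}$ are locally bounded by \eqref{e.holder}, and they have the same limit on $[-1,1]$. By Vitali's theorem they converge on $\mathbb C$ to an even entire function $\Psi_*$.

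Thus $\|W_n-\Psi_*\|_4$ is at most $C2^{-\delta n}$ on $[-1,1]$ and is bounded on every disc. Apply Lemma \ref{l.interp} to $z\mapsto\E[(W_n(z)-\Psi_*(z))F]$ for each $F$ with $\|F\|_{4/3}\le1$. This proves the proposition, with $\delta$ halved.
\end{proof}

\subsection{Proof of Theorem \ref{t.laplace} and Corollary \ref{c.dipole}}

\begin{proof}[Proof of \eqref{e.one} and \eqref{e.two}]
For bounded $N$, or bounded $|x|$, the claims follow from \eqref{e.BLexp}. Otherwise, let $h$ and $n$ be as in Lemma \ref{l.regular}(b). Then $X:=\phi(0)-S_n=(h,\nabla\phi)$ is $\cF_n$-measurable, and $\|e^{zX}\|_2\le C$. Apply Proposition \ref{p.core}, and then Proposition \ref{p.gauss} with $\cT=\Omega_N$:
\begin{align*}
\big\langle e^{z\phi(0)}\big\rangle_{\mu_N}&=e^{z^2\vv_n/2}\big\langle e^{zX}W_n(z)\big\rangle_{\mu_N}\\
&=e^{z^2\vv_n/2}\Big(\Psi_*(z)\,e^{z^2|h|_2^2/2\ah}+O(N^{-\delta})\Big)=e^{z^2G_N(0)/2\ah}\big(\Psi_*(z)+O(N^{-\delta})\big).
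\end{align*}
The last step uses $|h|_2\le C$ and Lemma \ref{l.regular}(b). By \eqref{e.GN0}, this is \eqref{e.one} with
\[
\Psi(z):=\mathsf r^{\g z^2/2}\,e^{c_*z^2/2\ah}\,\Psi_*(z).
\]
This function is even, real on $\R$, and satisfies $\Psi(0)=1$.

Next let $h$ and $n$ be as in Lemma \ref{l.regular}(c), and let a superscript $x$ denote objects centered at $x$. Then $\phi(0)-\phi(x)=S_n-S_n^x+(h,\nabla\phi)$, and the last term is determined by the field outside the two discs. Given that field, the two discs are independent. Hence
\begin{align*}
\big\langle e^{z(\phi(0)-\phi(x))}\big\rangle_{\mu_N}&=e^{z^2\vv_n}\big\langle e^{z(h,\nabla\phi)}\,W_n(z)\,W_n^x(-z)\big\rangle_{\mu_N}\\
&=e^{-z^2G(x)/\ah}\big(\Psi_*(z)^2+O(|x|^{-\delta})\big).
\end{align*}
By \eqref{e.G}, this is \eqref{e.two}.
\end{proof}

\begin{proof}[Proof of the positivity statements]
Fix $z$, either real or, under the positive definiteness assumption, purely imaginary. Let $n$ and $X$ be as in the proof of \eqref{e.one}. For a fixed $m$ and $\theta\in\{0,1,2\}$, set
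\[
Z(\theta):=\big\langle e^{z(\phi(0)-\theta S_m)}\big\rangle_{\mu_N}.
\]
We claim that these numbers are positive and that
\begin{equation}\label{e.logconvex}
Z(1)^2\le C_m\,Z(0)\,Z(2),
\end{equation}
with $C_m$ independent of $N$. For real $z$ this is Cauchy--Schwarz.

For $z=is$, Bochner's theorem gives $e^{-V(t)}=e^{-ct^2/2}\int e^{i\nu t}\rho(d\nu)$ for a finite positive measure $\rho$. Let $\Pi$ be the orthogonal projection onto $\nabla\Omega_N$. Gaussian integration shows that, for real $h$,
\[
\big\langle e^{i(h,\nabla\phi)}\big\rangle_{\mu_N}=\mathrm{const}\cdot\int e^{-|\Pi(h+\nu)|_2^2/2c}\prod_{e\in\cE(Q_N)}\rho(d\nu_e),
\]
with a positive constant. We use this with $h=s\nabla G_N-\theta s\one_{\cE_m}\nabla G$. The parallelogram identity and Cauchy--Schwarz give \eqref{e.logconvex} with $C_m=\exp(s^2\ah\vv_m/c)$.

By \eqref{e.product},
\[
Z(\theta)=e^{z^2(\vv_n-\vv_m)/2}\Big\langle e^{zX}e^{(1-\theta)zS_m}\prod_{k=m+1}^n(1+\err_k(z))\Big\rangle_{\mu_N}.
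\]
Since $z^2$ is real, Proposition \ref{p.gauss} shows that $\langle e^{zX}\rangle_{\mu_N}$ is bounded below by a positive constant for large $N$. By \eqref{e.holder} we can fix $m$ so large that $Z(1)\ge c'e^{z^2\vv_n/2}$ for all large $N$. For this $m$, \eqref{e.holder} and \eqref{e.BLexp} give $Z(2)\le C'e^{z^2\vv_n/2}$. Now \eqref{e.logconvex} yields $Z(0)\ge c''e^{z^2\vv_n/2}$. As $\vv_n=\g\log N+O(1)$, \eqref{e.one} shows that $\Psi(z)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.dipole}]
The formula is \eqref{e.two} with $\mathsf A(\zeta)=\mathsf r^{\pi^2\g}\Psi(i\pi)^2$. Note that $\Psi(i\pi)$ is real. For $\zeta\le0$ the function $e^{-\zeta\cos t}$ is positive definite, so $\mathsf A(\zeta)>0$.

The constants in \eqref{e.one}, and the bounds on $\Psi$ on discs, depend on $V$ only through $\lambda$ and $\Lambda$. They are therefore uniform for $\zeta$ in compact subsets of $(-1,1)$. So $\g=\lim_N\var_{\mu_N}\phi(0)/\log N$ is a locally uniform limit of continuous functions of $\zeta$. By \eqref{e.one}, the same then holds for $\Psi(i\pi)$. Hence $\mathsf A$ is continuous, and it stays positive in a neighborhood of $\zeta=0$.
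\end{proof}

\section{A Mermin--Wagner bound}\label{s.MW}

It remains to prove Lemma \ref{l.MW}. As in \cite[Section 6]{Wu}, each layer contributes one factor, obtained by deforming the field in that layer.

\begin{proof}[Proof of Lemma \ref{l.MW}]
Let $u\in\cT_k$ be the function given by Lemma \ref{l.regular}(a). For $k$ at least some constant $k_0$, we have $(h_k,\nabla u)\ge c$ and $|\nabla u|_2\le C$. Let $\E^t$ be $\E_{\cT_k}$ tilted by $e^{t(h_k,\nabla\phi)}$, and put $\Theta:=(\nabla u,V'(\nabla\phi)-th_k)$. Integration by parts in the direction $u$ gives $\E^t\Theta=0$ and
\[
\E^t\big[\Theta\,e^{is(h_k,\nabla\phi)}\big]=is\,(h_k,\nabla u)\,\E^te^{is(h_k,\nabla\phi)} .
\]
By \eqref{e.BL}, $\E^t\Theta^2\le\Lambda^2|\nabla u|_2^2/\lambda\le C$. Thus there is $C_*$, independent of $t$, such that
\[
|M_k(t+is)|\le\frac{C_*}{|s|}\,M_k(t)\qquad(k\ge k_0).
\]
For every $k$ we also have $|M_k(t+is)|\le M_k(t)$.

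Choose $n$ with $N/8<2^n\le N/4$. Apply \eqref{e.product} with $m=-1$ and $F=e^{z(\phi(0)-S_n)}$, first for $z=t+is$ and then for $z=t$. This gives
\[
\big|\big\langle e^{(t+is)\phi(0)}\big\rangle_{\mu_N}\big|\le(C_*/|s|)^{n-k_0}\big\langle e^{t\phi(0)}\big\rangle_{\mu_N}\qquad(|s|\ge C_*).
\]
Since $n-k_0\ge\log N$ for large $N$, the lemma follows.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AD} S.~Armstrong and P.~Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. arXiv:2203.14926.

\bibitem{AW} S.~Armstrong and W.~Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. \emph{Comm. Pure Appl. Math.}, 75:349--421, 2022.

\bibitem{BW} D.~Belius and W.~Wu. Maximum of the Ginzburg--Landau fields. \emph{Ann. Probab.}, 48:2647--2679, 2020.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.}, 22:366--389, 1976.

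\bibitem{BLL} H.~J. Brascamp, E.~H. Lieb and J.~L. Lebowitz. The statistical mechanics of anharmonic lattices. \emph{Bull. Inst. Internat. Statist.}, 46, 1975.

\bibitem{BY} D.~Brydges and H.-T. Yau. Grad $\phi$ perturbations of massless Gaussian fields. \emph{Comm. Math. Phys.}, 129:351--392, 1990.

\bibitem{BCS} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526.

\bibitem{CS} J.~G. Conlon and T.~Spencer. A strong central limit theorem for a class of random surfaces. \emph{Comm. Math. Phys.}, 325:1--15, 2014.

\bibitem{FMN} V.~F\'eray, P.-L. M\'eliot and A.~Nikeghbali. Mod-$\phi$ convergence I: normality zones and precise deviations. arXiv:1304.2934.

\bibitem{FGP} F.~Flandoli, M.~Gubinelli and E.~Priola. Well-posedness of the transport equation by stochastic perturbation. \emph{Invent. Math.}, 180:1--53, 2010.

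\bibitem{FSe} T.~Funaki and S.~Sethuraman. Schauder estimate for quasilinear discrete PDEs of parabolic type. arXiv:2112.13973.

\bibitem{FS} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.}, 185:1--36, 1997.

\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\phi$ interface model. \emph{Ann. Probab.}, 29:1138--1172, 2001.

\bibitem{LL} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{Mi} J.~Miller. Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain. \emph{Comm. Math. Phys.}, 308:591--639, 2011.

\bibitem{MT} F.~Murat and L.~Tartar. $H$-convergence. In \emph{Topics in the Mathematical Modelling of Composite Materials}, pages 21--43. Birkh\"auser, 1997.

\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.}, 183:55--84, 1997.

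\bibitem{RY} D.~Revuz and M.~Yor. \emph{Continuous Martingales and Brownian Motion}. Third edition, Springer, 1999.

\bibitem{SWZ} F.~Schweiger, W.~Wu and O.~Zeitouni. Tightness of the maximum of Ginzburg--Landau fields. arXiv:2403.11500.

\bibitem{Wu} W.~Wu. Local central limit theorem for gradient field models. arXiv:2202.13578.

\end{thebibliography}

\end{document}
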